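# Trivialization of C(X)-algebras with strongly self-absorbing fibres beyond finite dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dadarlat and Winter proved that a separable unital $C(X)$-algebra whose fibres are all isomorphic to a strongly self-absorbing $C^*$-algebra $D$ is trivial if $X$ is finite-dimensional. We prove this for every compact metrizable $X$ with Haver's property C, in particular for every countable-dimensional $X$. Conversely, every strongly infinite-dimensional $X$ carries a nontrivial field with fibre the Jiang–Su algebra $\mathcal Z$. Over the Hilbert cube we construct nontrivial $D$-stable fields for every $D\not\cong\mathcal O_2$. This answers the question of Dadarlat and Winter about $\mathcal Z$ and $\mathcal O_\infty$.

## 1. Introduction

Throughout, $X$ is a nonempty compact metrizable space and $D$ is a strongly self-absorbing $C^*$-algebra. A *$D$-field over $X$* is a separable unital $C(X)$-algebra all of whose fibres are isomorphic to $D$. Such an algebra is automatically a continuous field [DW1, 1.2]. It is *trivial* if it is isomorphic to $C(X)\otimes D$ as a $C(X)$-algebra.

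### Known results

Dadarlat and Winter [DW1] proved that every $D$-field is trivial if $\dim X<\infty$ and $D$ is $K_1$-injective. The cases $\mathcal O_2$ and $\mathcal O_\infty$ are due to Dadarlat [D1]. Winter [W] later showed that $K_1$-injectivity is automatic. Hirshberg, Rørdam and Winter [HRW] proved that, for $\dim X<\infty$, a separable $C(X)$-algebra with $D$-stable fibres is $D$-stable.

To my knowledge the hypothesis $\dim X<\infty$ has not been weakened. The results over general spaces assume more about the field. Locally trivial $D$-fields are trivial because $\operatorname{Aut}(D)$ is contractible (Dadarlat–Pennig [DP]). There are also E-theoretic criteria for strongly purely infinite fields (Dadarlat–Meyer [DM]).

Nontrivial fields are known for UHF algebras of infinite type over $\prod_{\mathbb N}S^2$ [HRW], and for $\mathcal O_2$ over the Hilbert cube [D2]. These examples are not $D$-stable. Whether nontrivial fields exist for $\mathcal Z$ or $\mathcal O_\infty$ was left open in [DW1].

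### New results

The space $X$ is a *C-space* if, for every sequence $\mathcal U_1,\mathcal U_2,\dots$ of open covers, there are families $\mathcal V_n$ of pairwise disjoint open sets such that each member of $\mathcal V_n$ lies in a member of $\mathcal U_n$ and $\bigcup_n\mathcal V_n$ covers $X$. It is *weakly infinite-dimensional* if this holds for all sequences of two-element covers. Otherwise it is *strongly infinite-dimensional*.

Every compactum that is a countable union of finite-dimensional subspaces is a C-space. So is Pol's compactum [P], which is not such a union. See [AG] and [E, Chapter 6].

**Theorem A.** *Let $X$ be a C-space and $A$ a separable unital $C(X)$-algebra.*

1. *If every fibre of $A$ is $D$-stable, then $A\cong A\otimes D$ as $C(X)$-algebras.*
2. *If every fibre of $A$ is isomorphic to $D$, then $A\cong C(X)\otimes D$ as $C(X)$-algebras.*

**Theorem B.** *Over every strongly infinite-dimensional $X$ there is a $\mathcal Z$-field $A$ that admits no unital $*$-homomorphism $\mathcal Z\to A$. In particular, $A$ is neither trivial nor $\mathcal Z$-stable.*

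Together these give
$$X\text{ is a C-space}\ \Longrightarrow\ \text{all $D$-fields over $X$ are trivial, for all }D\ \Longrightarrow\ X\text{ is weakly infinite-dimensional}.$$
The outer conditions differ only in the size of the covers allowed. Whether they are equivalent for compacta is a delicate question of dimension theory (see [F]). We do not decide the spaces, if any, that lie between them.

Theorem B concerns only the fibre $\mathcal Z$. Over the Hilbert cube we can treat every fibre.

**Theorem C.** *There is a $\mathcal Z$-field $A$ over the Hilbert cube such that the $D$-field $A\otimes D$ is nontrivial for every strongly self-absorbing $D\not\cong\mathcal O_2$.*

Combined with [D2], this shows that the Dadarlat–Winter theorem fails over the Hilbert cube for every $D$, with no UCT assumption. For $D\not\cong\mathcal O_2$ it fails even among $D$-stable fields.

### Methods and credit

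Theorem A follows from a local-to-global principle for Elliott's one-sided intertwining argument. The proof does not use the finite-dimensional theorems. Successively finer local approximations appear in [DW1, §2], and our use of property C is in the spirit of Uspenskij's selection theorem [U].

Theorem B uses twisted point evaluations, an idea of Villadsen [V] that was used in [DHTW] to obstruct embeddings of $\mathcal Z$. Characteristic classes are not available over a general base. We replace them by a coincidence argument for a matrix version of the Dixmier–Douady field of Hilbert spaces [DD]. A different fixed-point obstruction for Hilbert modules appears in [RRT]. Theorem C uses infinite products of Bott classes, as do [HRW] and [D2].

## 2. Preliminaries

We use the following known results.

**(P1)** [DW1, 1.2 and Lemma 2.4] Let $E$ be a $C(X)$-algebra and $a\in E$. Then $x\mapsto\|a_x\|$ is upper semicontinuous, with maximum $\|a\|$. If $B\subset E$ is a $C(X)$-subalgebra, then $B_x$ is the image of $B$ in $E_x$. If $\operatorname{dist}(a_x,B_x)<\varepsilon$ for all $x$, then $\operatorname{dist}(a,B)<\varepsilon$. We also use the standard fact that taking fibres commutes with inductive limits and with tensoring by a nuclear algebra.

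**(P2)** [TW], [W] The algebra $D$ is simple and nuclear, and $D\cong D^{\otimes\infty}\cong D\otimes\mathcal Z$. It is $K_1$-injective, and it is either purely infinite or has a tracial state. By [DW2, Theorem 2.2], the maps $d\mapsto 1\otimes d$ and $d\mapsto d\otimes1$ from $D$ to $D\otimes D$ are approximately unitarily equivalent through unitaries homotopic to $1$.

**(P3)** [R, Proposition 2.3.5] Let $B\subset E$ be a unital inclusion of separable $C^*$-algebras. Suppose that for all finite $S\subset B$, $R\subset E$ and all $\varepsilon>0$ there is a unitary $u\in E$ with $\|[u,s]\|<\varepsilon$ for $s\in S$ and $\operatorname{dist}(uyu^*,B)<\varepsilon$ for $y\in R$. Then the inclusion is approximately unitarily equivalent to an isomorphism $B\to E$. This isomorphism necessarily fixes the elements of $B$ that are central in $E$.

**(P4)** [TWW, Corollary D] Separable, unital, simple, infinite-dimensional $C^*$-algebras of finite nuclear dimension that satisfy the UCT are classified by the Elliott invariant. This theorem rests on work of Elliott, Gong, Lin, Niu and many others.

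**(P5)** [J] If $B$ is unital and $\mathcal Z$-stable, then every class in $K_1(B)$ is represented by a unitary in $B$.

The next lemma will identify the fibres in Theorems B and C.

**Lemma 2.1.** *Let $E$ be the limit of a unital system $\varphi_n:E_{n-1}\to E_n$ of separable $C^*$-algebras that satisfy the UCT and have uniformly bounded nuclear dimension. Suppose that:*

1. *$E$ is simple, $E\ne\mathbb C$, $K_1(E)=0$, and $K_0(E)\cong\mathbb Z$ is generated by $[1]$;*
2. *there are $\delta>0$ and tracial states $\tau_n$ on $E_{n-1}$ such that $\tau\circ\varphi_n\ge\delta\tau_n$ for all $n$ and all tracial states $\tau$ on $E_n$.*

*Then $E\cong\mathcal Z$.*

*Proof.* By compactness, $E$ has a tracial state. Let $\mu$ be a bounded self-adjoint tracial functional on $E_n$ with $\mu(1)=0$. By the Jordan decomposition, $\mu=\frac12\|\mu\|(\tau-\tau')$ for tracial states $\tau,\tau'$. Subtracting $\delta\tau_n$ from both $\tau\circ\varphi_n$ and $\tau'\circ\varphi_n$ gives $\|\mu\circ\varphi_n\|\le(1-\delta)\|\mu\|$. Iterating shows that any two tracial states of $E$ agree on every stage, so the trace is unique.

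The trace forces $K_0(E)^+=\mathbb Z_{\ge0}[1]$. Since $E\neq\mathbb C$ and $[1]$ generates $K_0(E)$, the algebra $E$ is not a matrix algebra. The UCT and bounds on nuclear dimension pass to inductive limits (for the latter, see [WZ]). Now apply (P4). ∎

## 3. Proof of Theorem A

Call a unital inclusion $B\subset E$ *compressible* if, for all compact sets $S\subset B$, $R\subset E$ and all $\varepsilon>0$, there is a norm-continuous path $u:[0,1]\to U(E)$ with $u(0)=1$ such that
$$\|[u(t),s]\|<\varepsilon,\qquad \operatorname{dist}\big(u(1)yu(1)^*,B\big)<\varepsilon\qquad(t\in[0,1],\ s\in S,\ y\in R).$$
Since conjugation is isometric, it suffices to check this for finite sets $S,R$ taken from dense subsets of $B,E$.

**Lemma 3.1.** *If $B$ is unital and $D$-stable, then $B\otimes1\subset B\otimes D$ is compressible.*

*Proof.* Identify $B$ with $B\otimes D^{\otimes\infty}$ and let $B_n=B\otimes D^{\otimes n}$. We may assume that $S$ is a finite subset of $B_n\otimes 1$ and that $R$ is a finite subset of the algebraic tensor product $B_n\odot D$.

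The $(n+1)$-st factor of $D^{\otimes\infty}$ and the last factor $D$ generate a copy of $D\otimes D$ that commutes with $B_n\otimes1$. By (P2), this copy contains a path of unitaries starting at $1$ whose endpoint moves any given finite subset of the last factor arbitrarily close to the $(n+1)$-st factor. The path commutes with $S$, and its endpoint moves $R$ arbitrarily close to $B_{n+1}\otimes 1$. ∎

**Theorem 3.2.** *Let $X$ be a C-space, $E$ a unital $C(X)$-algebra, and $B\subset E$ a $C(X)$-subalgebra containing the unit. If $B_x\subset E_x$ is compressible for every $x$, then $B\subset E$ is compressible.*

*Proof.* Fix $S,R,\varepsilon$ and put $\varepsilon_n=2^{-n}\varepsilon$ for $n\geq1$.

**Step 1: local data.** We construct increasing sequences of compact sets $S_n\subset B$ and $R_n\subset E$, starting with $S_1=S$ and $R_1=R$. Suppose $S_n$ and $R_n$ are given.

For $x\in X$, apply compressibility of $B_x\subset E_x$ to the images of $S_n$ and $R_n$, with tolerance $\varepsilon_n$. The resulting path lies in the identity component of the unitary group of $C([0,1],E_x)$, so it lifts to a unitary path $u$ in $E$. Multiplying by $u(0)^*$, we may assume $u(0)=1$. Since $R_n$ is compact, there is a finite set $P\subset B$ such that the following hold at $z=x$:
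$$\|[u(t),s]_z\|<\varepsilon_n\qquad(t\in[0,1],\ s\in S_n),\tag{1}$$
$$\min_{b\in P}\|(u(1)yu(1)^*-b)_z\|<\varepsilon_n\qquad(y\in R_n).\tag{2}$$

The function $(z,a)\mapsto\|a_z\|$ is jointly upper semicontinuous, and $t,s,y$ range over compact sets. Hence (1) and (2) hold for all $z$ in a neighbourhood of $x$. We obtain a finite open cover $(U_{n,j})_j$ of $X$, with paths $u_{n,j}$ and finite sets $P_{n,j}$ that satisfy (1) and (2) on $U_{n,j}$. Put
$$S_{n+1}=S_n\cup\bigcup_jP_{n,j},\qquad R_{n+1}=\bigcup_j\{u_{n,j}(t)\,y\,u_{n,j}(t)^*: t\in[0,1],\ y\in R_n\}.$$

**Step 2: the global path.** Apply property C to these covers, and merge the members of each disjoint family according to a set $U_{n,j}$ containing them. By compactness we get $N$ and open sets $V_{n,j}\subset U_{n,j}$, $n\le N$, that cover $X$ and are pairwise disjoint for each fixed $n$. Choose continuous functions $f_{n,j}:X\to[0,1]$ vanishing outside $V_{n,j}$ such that, at every point, at least one of them equals $1$.

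For continuous $f:X\to[0,1]$ there is a unital $*$-homomorphism
$$C([0,1])\otimes E\to E,\qquad g\otimes a\mapsto(g\circ f)a.$$
Write $u[f]$ for the image of a path $u$, so that $u[f]_x=u(f(x))_x$. Define
$$v_n(t)=\prod_j u_{n,j}[tf_{n,j}],\qquad w(t)=v_N(t)\cdots v_1(t).$$
These are norm-continuous unitary paths starting at $1$.

At each $x$, the unitary $v_n(t)_x$ equals either $1$ or $u_{n,j}(tf_{n,j}(x))_x$ for some $j$ with $x\in U_{n,j}$. So (1) gives
$$\|[v_n(t),s]\|\le\varepsilon_n\qquad(s\in S_n).\tag{3}$$
In particular, $\|[w(t),s]\|<\varepsilon$ for $s\in S$.

**Step 3: the distance estimate.** Let $y\in R$ and $x\in X$. Choose $n,j$ with $f_{n,j}(x)=1$. By the definition of $R_2,\dots,R_n$, there is $y'\in R_n$ with
$$\big(\operatorname{Ad}(v_{n-1}(1)\cdots v_1(1))(y)\big)_x=y'_x.$$
Since $v_n(1)_x=u_{n,j}(1)_x$, inequality (2) shows that $v_n(1)_x$ conjugates $y'_x$ to within $\varepsilon_n$ of $b_x$, for some $b\in P_{n,j}\subset S_{n+1}$. By (3), conjugation by the remaining factors moves $b$ by at most $\varepsilon_{n+1}+\dots+\varepsilon_N$. Thus $(w(1)yw(1)^*)_x$ has distance less than $\varepsilon$ from $B_x$. Now apply (P1). ∎

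*Proof of Theorem A.* For part 1, the inclusion $A\otimes1\subset A\otimes D$ has fibres $A_x\otimes1\subset A_x\otimes D$. It is compressible by Lemma 3.1 and Theorem 3.2. By (P3) there is a $C(X)$-linear isomorphism $A\cong A\otimes D$.

For part 2, the fibres are nonzero, so $C(X)$ embeds in $A$. The inclusion $C(X)\otimes D\subset A\otimes D$ has fibres $1\otimes D\subset A_x\otimes D$. Each is isomorphic to the inclusion $D\otimes1\subset D\otimes D$. The same three results therefore give a $C(X)$-linear isomorphism $C(X)\otimes D\cong A\otimes D$. Combine this with part 1. ∎

## 4. Proof of Theorem B

We first construct fields of nonzero subspaces whose sections must have common zeros. We then build an inductive system, independent of $X$, and use these subspaces to cut out a subsystem at each point of $X$.

### 4.1. Sections with common zeros

For $r\ge1$, let $\Omega_r$ be the closed unit ball, in operator norm, of the complex $(r+1)\times r$ matrices. It is homeomorphic to a cube. For $T\in\Omega_r$ put
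$$L(T)=\operatorname{ran}(1-TT^*)\subset\mathbb C^{r+1}.$$
This subspace contains $\ker T^*$, so it is nonzero.

**Lemma 4.1.** *Let $X$ be strongly infinite-dimensional and let $r_1,r_2,\dots$ be positive integers. There are continuous maps $T_n:X\to\Omega_{r_n}$ with the following property. If $N\geq 1$ and $V_n:X\to M_{(r_n+1)\times r_n}(\mathbb C)$, $n\le N$, are continuous maps with $\operatorname{ran}V_n(x)\subset L(T_n(x))$ for all $x$, then $V_1,\dots,V_N$ have a common zero.*

*Proof.* Let $\{U_i^+,U_i^-\}$, $i\ge1$, be covers witnessing strong infinite-dimensionality. Choose continuous $f_i:X\to[-1,1]$ equal to $-1$ outside $U_i^+$ and to $1$ outside $U_i^-$.

Let $h:X\to[-1,1]^k$ be continuous and let $0<\lambda<1$. For each $i\le k$, the open sets $\{f_i>\lambda h_i\}\subset U_i^+$ and $\{f_i<\lambda h_i\}\subset U_i^-$ are disjoint. So these $2k$ sets do not cover $X$. Letting $\lambda\to1$ and using compactness, we find $x$ with $h(x)=(f_1(x),\dots,f_k(x))$.

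Group the $f_i$ into consecutive finite blocks and compose with homeomorphisms from cubes onto the $\Omega_{r_n}$. This gives maps $T_n$ such that every continuous map $X\to\prod_{n\le N}\Omega_{r_n}$ agrees with $(T_1,\dots,T_N)$ at some point.

Apply this to the maps $(T_n+V_n)/\lambda_n$, where $\lambda_n=\max(1,\|T_n+V_n\|)$. At a point of agreement we have $V_n=(\lambda_n-1)T_n$ for all $n\le N$. Suppose that $\lambda_n>1$ there. Then $\|T_n\|=1$ and $\operatorname{ran}T_n\subset L(T_n)$. But a unit vector fixed by $T_nT_n^*$ lies in $\operatorname{ran}T_n$ and is orthogonal to $L(T_n)$, a contradiction. So every $V_n$ vanishes at this point. ∎

### 4.2. Blocks

In the rest of this section, representations are unital and finite-dimensional. Two representations are *homotopic* if they are joined by a pointwise continuous path of representations. Unitarily equivalent representations are homotopic.

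Let $F=\bigoplus_{s=1}^lM_{d_s}$ with $\gcd(d_1,\dots,d_l)=1$, and put
$$\Lambda=\Big\{z\in\mathbb Z^l:\sum_sz_sd_s=0\Big\}.$$
Choose representations $\alpha_i^0,\alpha_i^1:F\to M_{N_i}$, $1\le i<l$, such that the differences $z^i$ of their multiplicity vectors form a basis of $\Lambda$. Such pairs exist: split the vectors of any basis into positive and negative parts. Adding the same representation to both members of a pair gives another valid choice. We call
$$E=\Big\{(b,(g_i))\in F\oplus\bigoplus_iC([0,1],M_{N_i}):\ g_i(0)=\alpha_i^0(b),\ g_i(1)=\alpha_i^1(b)\Big\}$$
a *block over $F$*, and write $q:E\to F$ for the quotient map.

Let $F'\subset F$ be a unital $C^*$-subalgebra. Then $q^{-1}(F')$ is an extension of $F'$ by $\bigoplus_iC_0((0,1),M_{N_i})$. It is therefore subhomogeneous, satisfies the UCT, and has nuclear dimension at most $2$ [WZ]. Its irreducible representations are those of $F'$ and the evaluations at interior points of the intervals.

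**Lemma 4.2.**

1. *If $K_0(F')\to K_0(F)$ is bijective, then $K_1(q^{-1}(F'))=0$, and $K_0(q^{-1}(F'))\cong\mathbb Z$ is generated by $[1]$.*
2. *Let $\pi$ be a representation of $E$ that contains $\gamma\circ q$ for every irreducible representation $\gamma$ of $F$. If $\sigma,\sigma'$ are representations of $E$ of equal dimension, then $\sigma\oplus k\pi$ and $\sigma'\oplus k\pi$ are homotopic for some $k$.*

*Proof.* (1) The six-term sequence is
$$0\to K_0(q^{-1}(F'))\to\mathbb Z^l\xrightarrow{\ \partial\ }\mathbb Z^{l-1}\to K_1(q^{-1}(F'))\to0,$$
where $\partial y=\pm(\langle z^i,y\rangle)_i$. Pairing with $d=(d_s)$ maps $\mathbb Z^l$ onto $\mathbb Z$ with kernel $\Lambda$. So $\Lambda$ is a direct summand, $\partial$ is onto, and $\ker\partial=\mathbb Zd$. The vector $d$ is the class of the unit.

(2) Let $\Gamma$ be the Grothendieck group of the semigroup of homotopy classes of representations of $E$. Moving interior evaluations to an endpoint shows that every representation is homotopic to one that factors through $q$. The resulting surjection $\mathbb Z^l\to\Gamma$ kills $\Lambda$, since $\alpha_i^0\circ q$ and $\alpha_i^1\circ q$ are homotopic.

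Hence $\sigma$ and $\sigma'$ have the same class in $\Gamma$. This means that $\sigma\oplus\rho$ is homotopic to $\sigma'\oplus\rho$ for some $\rho$. We may take $\rho$ to factor through $q$, and then it is a summand of a multiple of $\pi$. ∎

### 4.3. A family of finite-dimensional algebras

Given $r\ge1$ and $c\ge2$, put
$$W=\mathbb C\xi\oplus(\mathbb C^{r+1}\otimes\mathbb C^c),\qquad G=\operatorname{End}(W)\oplus M_c,$$
where $\xi$ is a unit vector. The two matrix sizes $1+(r+1)c$ and $c$ are coprime. Let $e\in\operatorname{End}(W)\oplus0$ be the projection onto $\mathbb C\xi$. Define
$$j:M_c\to G,\qquad j(a)=\big(0\oplus(1\otimes a),\,a\big),$$
so that $j(1)=1-e$.

For $T\in\Omega_r$, put
$$W(T)=\mathbb C\xi\oplus(L(T)\otimes\mathbb C^c),\qquad G(T)=\big(\operatorname{End}(W(T))\oplus0\big)+j(M_c).$$
Here $\operatorname{End}(W(T))$ is regarded as a corner of $\operatorname{End}(W)$. The subspace $W(T)$ reduces the first component of $j(M_c)$, so $G(T)$ is a unital $C^*$-subalgebra of $G$. Restricting the first component to $W(T)$ gives an isomorphism $G(T)\cong\operatorname{End}(W(T))\oplus M_c$. We record three properties.

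**(G1)** The map $K_0(G(T))\to K_0(G)$ is bijective. Indeed, minimal projections of the two summands have ranks $(1,0)$ and $(r+1-\dim L(T),\,1)$ in $G$.

**(G2)** In each irreducible representation of $G(T)$, the projection $j(1)$ has normalized trace at least $1/2$. This holds because $L(T)\ne0$.

**(G3)** Every element of $G(T_0)$ is the value at $T_0$ of a continuous map $g:\Omega_r\to G$ with $g(T)\in G(T)$ for all $T$. Indeed, the positive operator $P_T=1\oplus((1-TT^*)\otimes1)$ has range $W(T)$. So $G(T)$ consists of the elements $(P_TyP_T,0)+j(a)$ with $y\in\operatorname{End}(W)$ and $a\in M_c$, and these depend continuously on $T$.

### 4.4. The inductive system

Fix an integer $m\ge1$, to be specified in §4.6. We construct data $(r_n,c_n,W_n,\xi_n,G_n,e_n,j_n)$ as in §4.3, and write
$$F_n=G_1\otimes\dots\otimes G_n,\qquad H_n=W_1\otimes\dots\otimes W_n.$$
At the same time we construct blocks $q_n:E_n\to F_n$ and unital $*$-homomorphisms $\varphi_n:E_{n-1}\to E_n$. The matrix sizes of $F_n$ have greatest common divisor $1$, because this holds in each tensor factor.

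Start with $E_0=F_0=H_0=\mathbb C$. Whenever a block has been constructed, fix a dense sequence in it. Given $E_{n-1}$, choose a representation $\pi_n:E_{n-1}\to M_{c_n}$, with $c_n\ge2$, such that:

- $\pi_n$ contains every irreducible representation that factors through $q_{n-1}$;
- $\pi_n$ preserves the norms of the images in $E_{n-1}$ of the first $n$ terms of the dense sequences of $E_0,\dots,E_{n-1}$.

This is possible because each norm is attained in an irreducible representation. Put
$$r_n=m\,c_n\dim H_{n-1}.\tag{4}$$
This determines $G_n$. Define a unital $*$-homomorphism $\beta_n:E_{n-1}\to F_{n-1}\otimes G_n=F_n$ by
$$\beta_n(a)=q_{n-1}(a)\otimes e_n+1\otimes j_n(\pi_n(a)).\tag{5}$$

Let $\gamma$ be the tensor product of an irreducible representation of $F_{n-1}$ with the projection $G_n\to M_{c_n}$. Then $\gamma\circ\beta_n$ is a nonzero multiple of $\pi_n$.

Choose pairs $\alpha_i^0,\alpha_i^1$ for $F_n$ as in §4.2. By Lemma 4.2(2), after adding the same multiple of $\gamma$ to both members of each pair, there are paths $(\sigma_{i,t})_{t\in[0,1]}$ of representations of $E_{n-1}$ from $\alpha_i^0\circ\beta_n$ to $\alpha_i^1\circ\beta_n$. Add further copies of $\gamma$ to both members, and the corresponding constant summands to the paths. In this way we arrange that a multiple of $\pi_n$ occupies at least half the dimension of each $\sigma_{i,t}$.

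Let $E_n$ be the block defined by the resulting pairs, and set
$$\varphi_n(a)=\big(\beta_n(a),\,(t\mapsto\sigma_{i,t}(a))_i\big).$$

### 4.5. The field and its fibres

Let $X$ be strongly infinite-dimensional. Take the maps $T_n$ of Lemma 4.1 for the sequence (4), and put
$$F_n(x)=G_1(T_1(x))\otimes\dots\otimes G_n(T_n(x)),\qquad E_n(x)=q_n^{-1}(F_n(x)).$$
By (5), $\varphi_n(E_{n-1}(x))\subset E_n(x)$. So the algebras
$$A_n=\{a\in C(X,E_n):a(x)\in E_n(x)\text{ for all }x\}$$
form an inductive system. Its limit $A$ is a separable unital $C(X)$-algebra.

The fibre of $A_n$ at $x$ is $E_n(x)$. To see this, let $b\in E_n(x)$. By (G3) there is a continuous map $g:X\to F_n$ with $g(y)\in F_n(y)$ for all $y$ and $g(x)=q_n(b)$. If $s$ is a linear right inverse of $q_n$, then $y\mapsto b+s(g(y)-g(x))$ belongs to $A_n$ and takes the value $b$ at $x$. By (P1), it follows that
$$A_x=\varinjlim\,(E_n(x),\varphi_n).$$

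**Lemma 4.3.** *$A_x\cong\mathcal Z$ for every $x\in X$.*

*Proof.* We verify the hypotheses of Lemma 2.1, using the following observation.

$(\ast)$ *If $\sigma$ is an irreducible representation of $E_n(x)$, then a multiple of $\pi_n|_{E_{n-1}(x)}$ occupies at least half the dimension of $\sigma\circ\varphi_n|_{E_{n-1}(x)}$.*

For interior evaluations this was arranged in §4.4. For irreducible representations of $F_n(x)=F_{n-1}(x)\otimes G_n(T_n(x))$, it follows from (5) and (G2).

*K-theory.* By (G1), the map $K_0(F_n(x))\to K_0(F_n)$ is a tensor product of isomorphisms. By Lemma 4.2(1), each $E_n(x)$ has $K_1=0$ and $K_0\cong\mathbb Z$, generated by the unit. The same then holds for $A_x$. Also $A_x\ne\mathbb C$, because $E_1(x)$ has no characters by $(\ast)$ and $c_1\geq2$.

*Traces.* The extreme tracial states of the subhomogeneous algebra $E_n(x)$ are the normalized traces of its irreducible representations. By $(\ast)$, every tracial state $\tau$ on $E_n(x)$ satisfies $\tau\circ\varphi_n\ge\frac12\operatorname{tr}\circ\pi_n$ on $E_{n-1}(x)$, where $\operatorname{tr}$ is the normalized trace.

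*Simplicity.* A nonzero closed ideal of $A_x$ contains the nonzero image of some $a\in E_n(x)$. Let $\eta>0$ be the norm of this image. Choose a term $a'$ of the dense sequence of $E_n$ with $\|a-a'\|<\eta/3$. For $p\ge n$, the image of $a'$ in $E_p$ has norm greater than $2\eta/3$, and for large $p$ this norm is preserved by $\pi_{p+1}$. So $\pi_{p+1}$ does not kill the image of $a$.

By $(\ast)$, the image of $a$ in $E_{p+1}(x)$ is nonzero in every irreducible representation, and is therefore full. Thus the ideal contains $1$. ∎

### 4.6. The obstruction

Say that self-adjoint elements $a_1,\dots,a_m$ of a unital $C^*$-algebra have the *joint spectral value* $\lambda\in\mathbb R^m$ if $\sum_i(a_i-\lambda_i)^2$ is not invertible. Equivalently, some state $\omega$ satisfies $\omega(a_i)=\lambda_i$ and $\omega(a_i^2)=\lambda_i^2$ for all $i$. In particular, $|\lambda_i|\le\|a_i\|$.

**Lemma 4.4.** *Any $m$ self-adjoint elements of $A$ have a joint spectral value.*

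*Proof.* First let $a_1,\dots,a_m\in A_N$ be self-adjoint. Let $\rho:E_N\to\operatorname{End}(H_N)$ be $q_N$ followed by the tensor product of the projections $G_n\to\operatorname{End}(W_n)$. Put $\xi=\xi_1\otimes\dots\otimes\xi_N$. There is an orthogonal decomposition
$$H_N=\mathbb C\xi\ \oplus\ \bigoplus_{n=1}^N H_{n-1}\otimes(\mathbb C^{r_n+1}\otimes\mathbb C^{c_n})\otimes\xi_{n+1}\otimes\dots\otimes\xi_N .$$

The vector $\rho(a_i(x))\xi$ lies in $\bigotimes_nW_n(T_n(x))$. Its component in the $n$-th summand therefore lies in $H_{n-1}\otimes L(T_n(x))\otimes\mathbb C^{c_n}$. With respect to fixed bases of $H_{n-1}$ and $\mathbb C^{c_n}$, this component is a list of $c_n\dim H_{n-1}$ vectors in $L(T_n(x))$, depending continuously on $x$.

As $i$ runs from $1$ to $m$ we obtain $r_n$ such vectors, by (4). Use them as the columns of a matrix $V_n(x)$. By Lemma 4.1, all the $V_n$ vanish at some point $x$. Then $\xi$ is a common eigenvector of the $\rho(a_i(x))$, and the eigenvalues form a joint spectral value of $(a_i)$ in $A_N$.

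Next apply this to the images of the $a_i$ in $A_p$ for each $p\ge N$, obtaining values $\lambda^{(p)}$. Each $\lambda^{(p)}$ is also a joint spectral value at the stages between $N$ and $p$. Since non-invertibility is a closed condition, a limit point of the bounded sequence $(\lambda^{(p)})$ is a joint spectral value at every stage. It is then one in $A$, because an element that becomes invertible in the limit does so at a finite stage.

Finally, the set of self-adjoint $m$-tuples in $A$ that have a joint spectral value is closed, by boundedness of these values. We have shown that it is dense. ∎

*Proof of Theorem B.* Let $(z_i)$ be a dense sequence in the self-adjoint part of $\mathcal Z$. Suppose $z_1,\dots,z_m$ had a joint spectral value for every $m$. A weak$^*$ limit point of the corresponding states would satisfy $\omega(z_i^2)=\omega(z_i)^2$ for all $i$. It would therefore be a character, and $\mathcal Z$ has none.

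So we may choose $m$ such that $z_1,\dots,z_m$ have no joint spectral value. Their images under a unital $*$-homomorphism have none either. The algebra $A$ constructed with this $m$ is a $\mathcal Z$-field by Lemma 4.3. By Lemma 4.4 it receives no unital $*$-homomorphism from $\mathcal Z$. ∎

## 5. Proof of Theorem C

Let $\Delta$ be the closed unit disc and $\Delta^\circ$ its interior. Then $Q=\Delta^{\mathbb N}$ is the Hilbert cube. Put $\mathbb T^\circ=\mathbb T\setminus\{1\}$, let $z\in C(\mathbb T)$ be the coordinate function, and let $\tau$ be the trace of $\mathcal Z$.

### 5.1. A family of unitaries

Choose a self-adjoint $h\in\mathcal Z$ with spectrum $[-1,1]$, with positive and negative parts $h_\pm$. Put
$$I=C_0(\Delta^\circ\times\mathbb T^\circ)\otimes\overline{h_-\mathcal Zh_-}.$$
This is a full hereditary subalgebra of $C_0(\Delta^\circ\times\mathbb T^\circ)\otimes\mathcal Z$. So the inclusion is an isomorphism on K-theory, $K_1(I)\cong\mathbb Z$, and $I$ is $\mathcal Z$-stable [TW, §3].

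There is a unitary $v\in1+I$ whose class generates $K_1(I)$. Indeed, identify $I$ with $I\otimes\mathcal Z$. By split exactness, $K_1(I\otimes\mathcal Z)\cong K_1(I^+\otimes\mathcal Z)$, where $I^+$ is the unitization. Represent a generator by a unitary in $I^+\otimes\mathcal Z$ using (P5), and multiply it by the adjoint of its image in $1\otimes\mathcal Z$. This does not change its class, since $K_1(\mathcal Z)=0$.

Regard $v$ as a continuous map $\Delta\times\mathbb T\to U(\mathcal Z)$ with $v(\zeta,w)=1$ whenever $\zeta\in\partial\Delta$ or $w=1$. Put
$$u(\zeta,w)=v(\zeta,w)\,e^{2\pi ih_+}.$$
The elements $v(\zeta,w)-1$ and $e^{2\pi ih_+}-1$ lie in orthogonal hereditary subalgebras. So for $0\le g\in C_0(\mathbb T^\circ)$,
$$g(u(\zeta,w))=g(v(\zeta,w))+g(e^{2\pi ih_+})\ \ge\ g(e^{2\pi ih_+}).$$
The unitary $e^{2\pi ih_+}$ has spectrum $\mathbb T$, and $\tau$ is faithful. Hence the restriction of its spectral measure to $\mathbb T^\circ$ has the form $\delta\nu$, where $\delta>0$ and $\nu$ is a probability measure with support $\mathbb T$. We conclude that
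$$\text{the spectral measure of every }u(\zeta,w)\text{ with respect to $\tau$ dominates }\delta\nu.\tag{6}$$
In particular, every $u(\zeta,w)$ has spectrum $\mathbb T$.

### 5.2. The field

Let $E_n=C(\mathbb T)\otimes\mathcal Z^{\otimes n}$. For $\zeta\in\Delta$, define a unital $*$-homomorphism $\psi_{n,\zeta}:E_{n-1}\to E_n$ as follows. It is the identity on $\mathcal Z^{\otimes(n-1)}$, and it sends $z$ to $u(\zeta,\cdot)$, with values in the $n$-th copy of $\mathcal Z$. For $\zeta\in\partial\Delta$ its range lies in $1\otimes\mathcal Z^{\otimes n}$.

Put $A_0=C(\mathbb T)$ and, for $n\ge1$,
$$A_n=\{a\in C(\Delta^n,E_n):a(x)\in1\otimes\mathcal Z^{\otimes n}\text{ for }x\in\partial(\Delta^n)\}.$$
Define $\psi_n:A_{n-1}\to A_n$ by $\psi_n(a)(x,\zeta)=\psi_{n,\zeta}(a(x))$. The limit $A$ is a separable unital algebra over $C(Q)=\varinjlim C(\Delta^n)$. Its fibre at $x=(x_n)$ is the limit of the fibres of the $A_n$ at $(x_1,\dots,x_n)$.

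If some $x_n$ lies in $\partial\Delta$, then $A_x=\mathcal Z^{\otimes\infty}\cong\mathcal Z$. Otherwise $A_x=\varinjlim(E_n,\psi_{n,x_n})$, and we check the hypotheses of Lemma 2.1.

- The $E_n$ satisfy the UCT and have nuclear dimension at most $3$ [WZ]. The limit contains $\mathcal Z$, so it is not $\mathbb C$.
- We have $K_0(E_n)=\mathbb Z[1]$ and $K_1(E_n)=\mathbb Z[z]$. Moving $\zeta$ to $\partial\Delta$ shows that $\psi_{n,\zeta}$ kills $[z]$. So the limit has the required K-theory.
- Since $u(\zeta,w)$ has full spectrum, $\psi_{n,\zeta}$ followed by evaluation at any $w\in\mathbb T$ is injective. Thus nonzero elements have full image in $E_n$, and the limit is simple.
- Every tracial state of $E_n$ has the form $\mu\otimes\tau^{\otimes n}$. By (6), its composition with $\psi_{n,\zeta}$ dominates $\delta\,\nu\otimes\tau^{\otimes(n-1)}$.

So $A$ is a $\mathcal Z$-field. By (P2), $A\otimes D$ is a $D$-field.

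### 5.3. Nontriviality

Let $D\not\cong\mathcal O_2$. Then $[1_D]\ne0$ in $K_0(D)$. Otherwise $D$ has no tracial state, so it is purely infinite, and $[1_D]=0$ gives a unital embedding $\mathcal O_2\to D$. Then $D\cong D^{\otimes\infty}$ admits an approximately central sequence of such embeddings. Hence $D\cong D\otimes\mathcal O_2\cong\mathcal O_2$ by Kirchberg's absorption theorem; see [R, Chapters 4 and 7].

We claim that the class of $z\otimes1\in A_0\otimes D$ is nonzero in $K_1(A\otimes D)$. Evaluation at $w=1$ gives a split exact sequence
$$0\to J_n\to A_n\to C(\Delta^n)\otimes\mathcal Z^{\otimes n}\to0,\qquad J_n=C_0\big((\Delta^\circ)^n\times\mathbb T^\circ\big)\otimes\mathcal Z^{\otimes n}.$$
Hence $K_1(J_n\otimes D)\to K_1(A_n\otimes D)$ is injective.

For $s\in[0,1]$, the unitary $v(\zeta,w)e^{2\pi ish_+}$ is independent of $w$ when $\zeta\in\partial\Delta$. Using these unitaries in place of $u$ gives a homotopy from $\psi_n$ to the homomorphism $\psi_n':A_{n-1}\to A_n$ defined by $v$. The map $\psi_n'$ sends $J_{n-1}$ into $J_n$. Up to the order of the tensor factors, its restriction is $\mathrm{id}\otimes\theta$, where
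$$\theta:C_0(\mathbb T^\circ)\to C_0(\Delta^\circ\times\mathbb T^\circ)\otimes\mathcal Z,\qquad\theta(g)=g(v).$$

Both algebras here have $K_0=0$, and $\theta$ is an isomorphism on $K_1$ by the choice of $v$. Both satisfy the UCT, so $\theta$ is a KK-equivalence. Therefore all the maps $K_1(J_{n-1}\otimes D)\to K_1(J_n\otimes D)$ induced by the $\psi'_n$ are isomorphisms.

The class $[z\otimes1]\in K_1(J_0\otimes D)\cong K_0(D)$ corresponds to $[1_D]\ne0$. It is thus nonzero in every $K_1(A_n\otimes D)$, and hence in $K_1(A\otimes D)$. This proves the claim.

The image of this class in any fibre $A_x\otimes D$ is zero, since it comes from $K_1(A_x)=K_1(\mathcal Z)=0$. But $Q$ is contractible, so every fibre map of the trivial field $C(Q)\otimes D$ is injective on $K_1$. Hence $A\otimes D$ is not trivial. ∎
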